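\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{introNoether}{Theorem \ref{thm:Noether}}
\newtheorem*{introLie}{Theorem \ref{thm:Lie} and Corollary \ref{cor:dim}}
\newtheorem*{introVOA}{Corollary \ref{cor:VOA}}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
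\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Noether Currents in Completely Rational Conformal Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantum Noether theorem for completely rational conformal nets: every one-parameter group of internal symmetries is generated by a pointlike current of conformal weight one. The net is not assumed to come with any fields. We also show that its symmetry group is a compact Lie group, which is finite if there are no vectors of weight one. It follows that every derivation of a unitary vertex operator algebra generating a completely rational net is inner. The proof adapts the automatic continuity phenomenon for Tambara-Yamagami $\mathrm{W}^*$-tensor categories. A duality object produces invertible twisted sectors, these vary continuously with the symmetry, and their conformal weights form a nondegenerate quadratic form. The current is the derivative of this family at the vacuum.
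\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background and motivation}
In a Lagrangian field theory, a continuous symmetry comes with a conserved current. A quantum field theory given by its local algebras has no Lagrangian to vary, and whether a current exists is an old problem. Doplicher \cite{Dop82}, Doplicher and Longo \cite{DL83}, and Buchholz, Doplicher and Longo \cite{BDL86} showed that the split property allows one to implement a symmetry by local unitaries. They proposed to recover the current from these implementers. This was carried out by Carpi \cite{Car99} and by Morsella and Tomassini \cite{MT10} for some models in which the current is known beforehand.

The split property is not enough in general. The net generated by two commuting $U(1)$-currents is split, but the rotations mixing the two currents have no Noether current, see Appendix \ref{app:example}. Such failures were studied by Harlow and Ooguri \cite{HO21} and by Benedetti, Casini and Mag\'an \cite{BCM22}. The latter authors trace them to continuous families of sectors on which the symmetry acts, and suggest that there is no other obstruction. For chiral conformal field theory, this predicts that Noether's theorem holds for the completely rational nets of \cite{KLM01}, which have finitely many sectors. We prove this prediction. To our knowledge, it was open even for holomorphic nets.

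\subsection*{Noether currents}
Let $\A$ be a conformal net with vacuum $\Omega$, and write $V_1=\ker(L_0-1)$. A Hermitian vector $v\in V_1$ defines a pointlike field $J_v$ in the sense of Fredenhagen and J\"or\ss\ \cite{FJ96}. For a real function $f$ supported in an interval $I$, the smeared field $J_v(f)$ is a closed symmetric operator affiliated with $\A(I)$, with core $\A(I')\Omega$. We call $J_v$ a \emph{Noether current} for a one-parameter group of symmetries $g_t$ if
\[
\frac{d}{dt}\Big|_{t=0}g_t(b)=i[J_v(f),b]
\]
as forms on this core, whenever $f=1$ near the interval in which $b$ is localized. The precise statement is Definition \ref{def:Noether}.

\begin{introNoether}
Let $\A$ be a completely rational conformal net. Every continuous one-parameter subgroup of $\Aut(\A)$ has a Noether current.
\end{introNoether}

The group $\Aut(\A)$ is compact by \cite{DL84}. Compactness leaves room for infinite profinite groups of symmetries, which no current can detect. We rule these out as well.

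\begin{introLie}
Let $\A$ be a completely rational conformal net. Then $\Aut(\A)$ is a compact Lie group of dimension at most $\dim V_1$. In particular, it is finite if $V_1=0$.
\end{introLie}

\subsection*{Continuous families of twisted sectors}
Our starting point is an idea of Mar\'in-Salvador \cite{MS25}. He considers tensor categories with a locally compact group of invertible objects and a duality object $\tau$ which absorbs them. He assumes no continuity of the associators, and shows that the tensor structure forces it. The category is then governed by a continuous nondegenerate symmetric bicharacter, which for the group $\R$ is $e^{iaxy}$ with $a\neq0$. This category describes the twisted and untwisted representations of a $U(1)$-current \cite{MS26c}. We go in the opposite direction: we find the same structure inside an abstract net, and deduce the current from it. We use the method of \cite{MS25}, but not its classification theorem.

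Our duality object is the soliton $\tau$ of $\A\otimes\A$ twisted by the flip, whose square is the sum of the sectors $\rho\otimes\bar\rho$ \cite{LX04}. We conjugate $\tau$ by the symmetries $g\otimes1$. By a finiteness theorem of Izumi and Kosaki \cite{IK02}, for $g$ in a subgroup of finite index the result differs from $\tau$ by an invertible twisted sector. This argument is algebraic and says nothing about the dependence on $g$. Automatic continuity then shows that these sectors tend to the vacuum as $g\to e$. Their conformal weights satisfy
\[
h(g^2)=4h(g),\qquad h(g)>0\ \text{ for } g\neq e
\]
near the identity. This quadratic form takes the place of the bicharacter. It excludes small subgroups, and it gives $h(g_t)=\kappa t^2$ along a sequence $t\to0$.

The second half of the proof is analytic. We show that the ground state of an invertible sector of weight $h$ is locally within $O(\sqrt h)$ of the vacuum. We can therefore differentiate in $t$, and we identify the derivative with a current.

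Several ingredients have precedents. Twisted sectors of nets were developed by M\"uger \cite{Mug05} and, beyond the rational case, in \cite{MS26a}. Their anomalies for compact Lie groups are studied in \cite{BK26} for loop group nets, where the currents are part of the input. The principle that the normalized derivative of a primary field of vanishing weight becomes a current is familiar from degenerations of conformal field theories \cite{KS01,OW24}. Our estimate combines the index one case of a formula of Longo \cite{Lon97}, a mixed Schwarz inequality in the style of Kato \cite{Kat52}, and a version of the conformal cluster theorem \cite{FJ96}.

\subsection*{Noether currents in vertex operator algebras}
The algebraic counterpart of Noether's theorem is the question, going back to Dong and Griess \cite{DG02}, of whether all derivations of a rational vertex operator algebra are zero modes of weight one vectors.

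\begin{introVOA}
Let $V$ be a simple unitary strongly local vertex operator algebra whose conformal net is completely rational. Every derivation of $V$ is the zero mode of an element of $V_1$.
\end{introVOA}

According to the recent preprint \cite{OAI26}, every simple unitary strongly rational vertex operator algebra generates a completely rational net. None of our proofs depends on that preprint. In the setting of Corollary \ref{cor:VOA}, the operators $J_v(f)$ are also self-adjoint on their natural domains, and their exponentials implement the symmetry locally. For an abstract net we prove the commutator formula, and we make no claim about self-adjointness.

\section{Preliminaries}

\subsection{Conformal nets and their sectors}
An \emph{interval} is a nonempty, nondense, open connected subset $I\subset S^1$, and $I'$ is the interior of its complement. A \emph{conformal net} $\A$ is an irreducible, local, diffeomorphism covariant net of von Neumann algebras $\A(I)$ on a separable Hilbert space $H\neq\CC$, see \cite[Ch.~3]{CKLW18}. We write $\Omega$ for the vacuum and $U$ for the projective representation of $\mathrm{Diff}_+(S^1)$. It restricts to a unitary representation of the M\"obius group, and $U(r_t)=e^{itL_0}$ for the rotation $r_t$. Inner products are antilinear in the first variable, and $\omega(a)=\langle\Omega,a\Omega\rangle$.

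We use the following standard facts \cite{GL96,CKLW18}. Each $\A(I)$ is a type III factor for which $\Omega$ is cyclic and separating, and $\A(I)'=\A(I')$. By the Bisognano-Wichmann theorem, the modular group of $(\A(I),\Omega)$ is $U(\Lambda_I(s))$, where $\Lambda_I$ is the suitably parametrized group of M\"obius transformations preserving $I$. The modular conjugation implements the reflection in the endpoints of $I$. We have $\Lambda_{I'}(s)=\Lambda_I(-s)$ and $\Lambda_{\gamma I}(s)=\gamma\Lambda_I(s)\gamma^{-1}$. As $s\to\infty$, the operators $U(\Lambda_I(s))$ converge weakly to the projection onto $\CC\Omega$. Hence $\omega$ is the only normal state on $\A(I)$ invariant under $\Lambda_I$.

The net is \emph{completely rational} if it is split, strongly additive and of finite $\mu$-index. In this case $\A\otimes\A$ is completely rational, and both nets have finitely many irreducible sectors \cite{KLM01}.

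The group $\Aut(\A)$ consists of the unitaries $g$ which fix $\Omega$ and normalize every $\A(I)$. We give it the strong topology and write $g(a)=gag^*$. It commutes with $U$ \cite{CW05,CKLW18}, and it is compact and metrizable if $\A$ is split \cite{DL84}. For a compact subgroup $K$, the fixed point algebras form a conformal net $\A^K$ on $H^K$, which is strongly additive if $\A$ is \cite[Thm.~2.4]{Xu05}. When $K$ is abelian, an operator $a$ has \emph{charge} $\chi\in\hat K$ if $k(a)=\chi(k)a$ for all $k\in K$.

A \emph{representation} $\pi$ of a net $\B$ is a family of normal unital representations $\pi_I$ of the algebras $\B(I)$ on one separable Hilbert space $H_\pi$, compatible with inclusions. We call $\pi$ \emph{invertible} if $\pi_I(\B(I))=\pi_{I'}(\B(I'))'$ for all $I$.

We identify $S^1\setminus\{-1\}$ with $(-\pi,\pi)$ by the angle $\vartheta$. An interval is \emph{bounded} if its closure does not contain $-1$. For bounded intervals, $I<J$ means that $I$ lies to the left of $J$. Let $\B_\infty$ be the union of the algebras $\B(J)$ over bounded $J$. An automorphism $\alpha$ of $\B_\infty$ is \emph{localized} in a bounded interval $I$ if $\alpha(\B(J))=\B(J)$ for bounded $J\supset I$, and $\alpha$ is the identity on $\B(J)$ for bounded $J$ disjoint from $I$.

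\begin{theorem}\label{thm:sectors}
Let $\B$ be a strongly additive conformal net.
\begin{enumerate}
\item \cite{DFK04,Hen19,Wei06} Every representation $\pi$ carries a positive energy unitary representation $U_\pi$ of the universal cover of the M\"obius group, with $\Ad U_\pi(\gamma)\circ\pi_I=\pi_{\gamma I}\circ\Ad U(\gamma)$. It is obtained by applying $\pi$ to localized diffeomorphisms. In particular, let $\gamma_t$ be the flow of a vector field which is supported in $J$ and equals $\partial_\vartheta$ near $\bar I$. For $|t|\le t_1$, with $t_1>0$ depending only on the vector field and on $I$,
\begin{equation}\label{eq:rotation}
U_\pi(r_t)=\pi_J\big(U(\gamma_t)\big)\,\pi_{I'}\big(U(\gamma_t)^*U(r_t)\big).
\end{equation}
\item \cite[App.~B]{KLM01} An automorphism $\alpha$ localized in $I$ defines an invertible representation $\pi^\alpha$ on the vacuum Hilbert space, with $\pi^\alpha_{I'}=\id$ and $\pi^\alpha_J=\alpha|_{\B(J)}$ for bounded $J$.
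\item \cite{GL96} On $\pi^\alpha$, the rotation by $2\pi$ is the scalar given by the self-braiding of $\alpha$.
\end{enumerate}
\end{theorem}

In (ii), transportability is automatic, since conjugating $\alpha$ by a diffeomorphism with bounded support changes it by an inner automorphism of $\B_\infty$.

We denote the generators of $U_\pi$ again by $L_0,L_{\pm1}$. For invertible $\pi$, the operator $e^{2\pi iL_0}$ is a scalar, so $L_0$ has a smallest eigenvalue $h\geq0$, the \emph{weight} of $\pi$. A \emph{ground state} is a unit vector $\sigma$ with $L_0\sigma=h\sigma$. It satisfies $L_1\sigma=0$ and $\|L_{-1}\sigma\|^2=2h$. The self-braiding of $\alpha^2$ is the fourth power of that of $\alpha$, so (iii) gives
\begin{equation}\label{eq:spin}
h(\alpha^2)\equiv4h(\alpha)\pmod\Z .
\end{equation}

\subsection{Currents}
Let $V_1=\ker(L_0-1)\subset H$, and let $H_1$ be the closed M\"obius invariant subspace generated by $V_1$. For $v\in V_1$ and a real smooth function $f=\sum_n\hat f(n)e^{in\vartheta}$ on $S^1$, we set
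\[
\xi_v(f)=\sum_{n\geq1}\hat f(-n)\frac{L_{-1}^{n-1}v}{(n-1)!}\in H_1 .
\]
Let $\Theta$ be the modular conjugation of the upper half circle, which commutes with $L_0$ and $L_{\pm1}$. A vector $v\in V_1$ is \emph{Hermitian} if $\Theta v=-v$. The Hermitian vectors make up a real form $V_1^\R$ of $V_1$. Finally, let $\Scal(I)$ be the closure of $\{a\Omega\mid a=a^*\in\A(I)\}$.

\begin{proposition}\label{prop:oneparticle}
Let $v,w\in V_1^\R$.
\begin{enumerate}
\item For a M\"obius transformation $\gamma$, we have $U(\gamma)\xi_v(f)=\xi_v(f\circ\gamma^{-1})$.
\item We have $-2\Im\langle\xi_v(f_1),\xi_w(f_2)\rangle=\frac{\langle v,w\rangle}{2\pi}\int_{S^1}f_1'f_2\,d\vartheta$.
\item The space $\Scal(I)$ is the direct sum of its intersections with $\CC\Omega$, $H_1$ and $(\CC\Omega\oplus H_1)^\perp$. The second summand is the closed real span of the vectors $\xi_v(f)$ with $v\in V_1^\R$ and $\operatorname{supp}f\subset I$.
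\end{enumerate}
\end{proposition}
\begin{proof}
The three subspaces in (iii) are invariant under the M\"obius group and under $\Theta$. They therefore reduce the Tomita operator of $\A(I)$, whose space of fixed points is $\Scal(I)$. An orthonormal basis of $V_1^\R$ identifies $H_1$, together with $U$ and $\Theta$, with a direct sum of copies of the one-particle space of the $U(1)$-current. For that space, the statements are standard, see \cite{GLW98}.
\end{proof}

Let $v\in V_1^\R$ and $\operatorname{supp}f\subset I$. Since $\xi_v(f)\in\Scal(I)$, the operator $a\Omega\mapsto a\,\xi_v(f)$ on $\A(I')\Omega$ is symmetric. Its closure $J_v(f)$ is affiliated with $\A(I)$. This is the field of \cite{FJ96}. The vacuum expectation value of $i[J_v(f),x]$ is the normal functional
\[
C_v^f(x)=i\langle\xi_v(f),x\Omega\rangle-i\langle\Omega,x\,\xi_v(f)\rangle,
\]
which makes sense for all real smooth $f$ and all $x\in B(H)$. For self-adjoint $x$, it equals $-2\Im\langle\xi_v(f),x\Omega\rangle$.

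\begin{definition}\label{def:Noether}
Let $g_t$ be a continuous one-parameter subgroup of $\Aut(\A)$ and let $v\in V_1^\R$. The field $J_v$ is a \emph{Noether current} for $g_t$ if
\begin{equation}\label{eq:Ward}
\frac{d}{dt}\Big|_{t=0}\omega\big(a\,g_t(b)\big)=C_v^f(ab)
\end{equation}
for all intervals $I_1,I_2$ with disjoint closures, all $a\in\A(I_1)$ and $b\in\A(I_2)$, and all real smooth $f$ which equal $0$ near $\bar I_1$ and $1$ near $\bar I_2$.
\end{definition}

Taking $a=a_1^*a_2$, we see that \eqref{eq:Ward} is the commutator formula of the introduction between the vectors $a_1\Omega$ and $a_2\Omega$.

The right-hand side of \eqref{eq:Ward} does not depend on the choice of $f$. Indeed, two choices differ by a sum of two functions, each supported in one of the gaps between $I_1$ and $I_2$. For such a function $f_0$, the vector $\xi_v(f_0)$ is a limit of vectors $c\,\Omega$ with $c$ self-adjoint and commuting with $ab$. Hence $C^{f_0}_v(ab)=0$.

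\section{Continuous families of twisted automorphisms}\label{sec:twisted}

In this section, $\A$ is a completely rational conformal net, $G=\Aut(\A)$ and $\D=\A\otimes\A$. For $g\in G$, we write $\tilde g=g^{-1}\otimes g\in\Aut(\D)$. We construct $\tilde g$-twisted automorphisms of $\D$ for all $g$ close to the identity, make them equivariant, and compute their weights. Some general lemmas are postponed to Appendix \ref{app:technical}.

\subsection{Definition and construction}
Fix a bounded interval $I_0$ and let $M=\D(I_0)$. Its unitary group $\mathrm U(M)$ is a Polish group in the strong topology.

\begin{definition}
Let $k\in\Aut(\D)$. An endomorphism $\rho$ of $\D_\infty$ is \emph{$k$-localized} if it restricts to a normal endomorphism of $\D(J)$ for every bounded $J\supset I_0$, and
\[
\rho(a)=a\quad(a\in\D(J),\ J<I_0),\qquad\qquad\rho(a)=k(a)\quad(a\in\D(J),\ J>I_0).
\]
It is a \emph{twisted automorphism} of \emph{degree} $k$ if, in addition, $\rho(\D(J))=\D(J)$ for every bounded $J\supset I_0$.
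\end{definition}

The twisted automorphisms form a group $\Tw$. The degree is a homomorphism, and we denote its kernel by $\Tw_e$. Choose bounded intervals $I_0\subset J_1\subset J_2\subset\cdots$ exhausting $(-\pi,\pi)$. We topologize $\Tw$ as a subgroup of the Polish group $\prod_n\Aut(\D(J_n))$, where each factor has the topology of pointwise norm convergence on the predual. The subgroup $\Tw_e$ is closed in this product, hence Polish. The compact group $\Aut(\D)$ maps continuously to the product and normalizes $\Tw$.

\begin{proposition}\label{prop:inner}
The homomorphism $\Ad:\mathrm U(M)\to\Tw_e$ is continuous and open.
\end{proposition}
\begin{proof}
Continuity is clear. Each element of $\Tw_e$ defines an irreducible representation of $\D$ which is the identity on $\D(I_0')$. A unitary intertwiner between two such representations lies in $\D(I_0')'=M$. Since $\D$ has finitely many irreducible sectors, the image of $\Ad$ has finite index. The claim follows from Lemma \ref{lem:open}.
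\end{proof}

Let $F\in\Aut(\D)$ be the flip of the two tensor factors. The existence of the duality object is due to Longo and Xu. It is also the case of the group $\{e,F\}$ in M\"uger's theorem that the category of twisted endomorphisms of finite dimension is rigid and has objects of every degree.

\begin{theorem}[\cite{LX04}, {\cite[Secs.~2 and 3]{Mug05}}]\label{thm:tau}
There are $F$-localized endomorphisms $\tau,\bar\tau$ of $\D_\infty$ such that $\tau(M)\subset M$ is an irreducible subfactor of finite index, with canonical endomorphism $\tau\bar\tau|_M$. The $e$-localized endomorphism $\tau\bar\tau$ is a finite direct sum of irreducible sectors of $\D$.
\end{theorem}

We also need the finiteness of the set of Q-system structures on a sector, in the following form.

\begin{theorem}[\cite{IK02}]\label{thm:IK}
Let $M$ be a type III factor. Up to conjugation by unitaries of $M$, there are only finitely many irreducible subfactors of finite index in $M$ whose canonical endomorphism lies in a given sector.
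\end{theorem}

\begin{proposition}\label{prop:existence}
Let $\Ucal$ be a neighbourhood of $\id$ in $\Tw$. For every $g$ in some neighbourhood of $e$ in $G$, the set $\Ucal$ contains a twisted automorphism of degree $\tilde g$.
\end{proposition}
\begin{proof}
Let $G$ act on $M$ by $g\otimes1$, and consider the closed subgroup
\[
\Gamma=\big\{(u,g)\in\mathrm U(M)\rtimes G\ \big|\ \Ad u\circ(g\otimes1)\text{ maps }\tau(M)\text{ onto itself}\big\}.
\]
The subfactor $(g\otimes1)\tau(M)$ has canonical endomorphism $(g\otimes1)\tau\bar\tau(g\otimes1)^{-1}$. As $g\otimes1$ permutes the finitely many irreducible sectors of $\D$, these endomorphisms lie in finitely many sectors of $M$. By Theorem \ref{thm:IK}, the unitary conjugacy class of $\tau(M)$ has a finite orbit under $G$. Its stabilizer is the image of the projection $\Gamma\to G$. By Lemma \ref{lem:open}, this projection is open.

Let $(u,g)\in\Gamma$, and let $J\supset I_0$ be bounded. Write $J_-$ and $J_+$ for the (possibly empty) parts of $J\setminus\bar I_0$ to the left and to the right of $I_0$. By strong additivity,
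\[
\tau(\D(J))=\D(J_-)\vee\tau(M)\vee\D(J_+),
\]
so $\Ad u\circ(g\otimes1)$ maps $\tau(\D(J))$ onto itself. We can therefore define
\[
\theta_{u,g}=(g^{-1}\otimes1)\circ\tau^{-1}\circ\Ad u\circ(g\otimes1)\circ\tau,
\]
which restricts to an automorphism of each such $\D(J)$. It is the identity to the left of $I_0$. To the right of $I_0$, it acts as $(g^{-1}\otimes1)F(g\otimes1)F=\tilde g$. Hence $\theta_{u,g}\in\Tw$ has degree $\tilde g$.

Restriction of automorphisms to an invariant von Neumann subalgebra is continuous, so $(u,g)\mapsto\theta_{u,g}$ is continuous. It sends $(1,e)$ to $\id$. The preimage of $\Ucal$ is thus a neighbourhood of $(1,e)$ in $\Gamma$, and its projection is a neighbourhood of $e$ in $G$.
\end{proof}

\subsection{Equivariance}
We want to restrict twisted automorphisms to a fixed point net. The next two results are uniform in the subgroup, which will be needed to exclude small subgroups.

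\begin{proposition}\label{prop:equivariant}
For every neighbourhood $\Ucal$ of $\id$ in $\Tw$, there is a neighbourhood $\Ucal'$ with the following property. If $\theta\in\Ucal'$ and $K\subset\Aut(\D)$ is a closed abelian subgroup containing the degree of $\theta$, then $\Ucal$ contains a twisted automorphism of the same degree which commutes with $K$.
\end{proposition}
\begin{proof}
Since $\Omega$ is separating for $M$, unitaries $v\in M$ tend to $1$ strongly when $\Re\omega(v)\to1$. Choose $0<\delta<1/2$ and a neighbourhood $\Ucal_1$ of $\id$ such that $\Ad v^*\circ\theta\in\Ucal$ whenever $\theta\in\Ucal_1$ and $\Re\omega(v)>1-3\delta$. By Proposition \ref{prop:inner}, the set
\[
\mathcal W=\{\Ad z\mid z\in\mathrm U(M),\ |\omega(z)|^2>1-\delta\}
\]
is open in $\Tw_e$. The map $(k,\theta)\mapsto\theta k\theta^{-1}k^{-1}$ is continuous on $\Aut(\D)\times\Tw$, and it equals $\id$ when $\theta=\id$. By compactness of $\Aut(\D)$, there is a neighbourhood $\Ucal'\subset\Ucal_1$ such that, for $\theta\in\Ucal'$, this commutator lies in $\mathcal W$ whenever it has degree $e$.

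Let $\theta$ and $K$ be as in the statement. For $k\in K$, the commutator has degree $e$, so
\begin{equation}\label{eq:z}
\theta=\Ad z_k\circ k\theta k^{-1}
\end{equation}
for some $z_k\in\mathrm U(M)$ with $|\omega(z_k)|^2>1-\delta$. The unitary $z_k$ is unique up to a phase. Its class modulo phases is continuous in $k$, by Proposition \ref{prop:inner}. Applying \eqref{eq:z} twice shows that $z_{kl}$ is proportional to $z_k\,k(z_l)$. Hence the unitaries $Z_k=z_kk$ form a continuous projective representation of $K$.

Let $T$ be the average over $k\in K$ of the rank one projections onto $\CC Z_k\Omega$. It is positive, has trace one, commutes with $Z$, and satisfies $\langle\Omega,T\Omega\rangle>1-\delta$. Its largest eigenvalue therefore exceeds $1-\delta>1/2$ and is simple. Let $\zeta$ be a corresponding unit eigenvector. The other eigenvalues are smaller than $\delta$, so $|\langle\zeta,\Omega\rangle|^2>1-2\delta$.

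The line $\CC\zeta$ is invariant under $Z$, and we fix the phase of $z_k$ by requiring $Z_k\zeta=\zeta$. Now $Z$ is a strongly continuous unitary representation. The projection $P$ onto its invariant vectors satisfies $\|P\Omega\|^2>1-2\delta$. By Lemma \ref{lem:coboundary}, there is $v\in\mathrm U(M)$ with $z_k=v\,k(v)^*$ and $\Re\omega(v)>1-3\delta$. Then $\Ad v^*\circ\theta$ lies in $\Ucal$, and it commutes with $K$ by \eqref{eq:z}.
\end{proof}

Suppose that $\theta\in\Tw$ commutes with a closed subgroup $K$ containing its degree. Then $\theta$ restricts to an automorphism of $(\D^K)_\infty$ localized in $I_0$. We write $h_K(\theta)$ for the weight of the resulting representation of $\D^K$.

\begin{lemma}\label{lem:smallweight}
For every $\varepsilon>0$, there is a neighbourhood of $\id$ in $\Tw$ on which $h_K(\theta)<\varepsilon$ for all $K$ for which this number is defined.
\end{lemma}
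\begin{proof}
Otherwise, there are $\theta_n\to\id$ and $K_n$ with $h_{K_n}(\theta_n)\geq\varepsilon$. Let $\nu_n$ be the spectral measure, at the vector $\Omega$, of the operator $L_0$ of the $n$-th representation. It is a probability measure on $[\varepsilon,\infty)$. We apply \eqref{eq:rotation} with $I=I_0$ and a fixed bounded $J\supset\bar I_0$, and obtain
\[
\int e^{itx}\,d\nu_n(x)=\omega\big(\theta_n(U(\gamma_t))\,U(\gamma_t)^*\big),\qquad|t|\leq t_1 .
\]
The right-hand side tends to $1$ for each $t$. Averaging over $|t|\le t_1$ gives $\int\frac{\sin t_1x}{t_1x}\,d\nu_n(x)\to1$. This is impossible, as the integrand is bounded away from $1$ on $[\varepsilon,\infty)$.
\end{proof}

\subsection{The quadratic form}
For a closed abelian subgroup $K\subset G$, the map $k\mapsto\tilde k$ is an isomorphism onto a closed subgroup $\tilde K\subset\Aut(\D)$. We use it to identify the characters of $K$ and $\tilde K$.

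\begin{theorem}\label{thm:quadratic}
There is a closed neighbourhood $\Ocal$ of $e$ in $G$ with the following property. Let $K\subset G$ be a closed abelian subgroup and $\B=\D^{\tilde K}$. For each $g\in K\cap\Ocal$, there is an invertible representation $\pi^g$ of $\B$, of weight $h(g)<1/4$, such that the following hold.
\begin{enumerate}
\item Let $I_-<I_0<I_+$ be contained in a bounded interval $J$. If $b_-\in\D(I_-)$ has charge $\bar\chi$ and $b_+\in\D(I_+)$ has charge $\chi$, then
\[
\pi^g_J(b_-b_+)=\chi(g)\,\pi^g_{I_0'}(b_-b_+).
\]
\item If $g^2\in\Ocal$, then $h(g^2)=4h(g)$.
\item If $g\neq e$, then $h(g)>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{lem:smallweight} and Proposition \ref{prop:inner}, there is a neighbourhood $\Ucal_0$ of $\id$ in $\Tw$ on which all weights are less than $1/4$, and whose elements of degree $e$ are of the form $\Ad u$ with $\omega(u)\neq0$. Choose a symmetric neighbourhood $\Ucal$ with $\Ucal^3\subset\Ucal_0$. By Propositions \ref{prop:existence} and \ref{prop:equivariant}, there is a closed neighbourhood $\Ocal$ of $e$, independent of $K$, such that each $g\in K\cap\Ocal$ admits some $\theta_g\in\Ucal$ of degree $\tilde g$ commuting with $\tilde K$. Let $\pi^g$ be the representation of $\B$ defined by $\theta_g$.

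For (i), note that $b_-b_+$ belongs to both $\B(J)$ and $\B(I_0')$. The map $\pi^g_{I_0'}$ is the identity, whereas $\pi^g_J(b_-b_+)=\theta_g(b_-)\theta_g(b_+)=\chi(g)b_-b_+$.

For (ii), the element $\theta_g^2\theta_{g^2}^{-1}\in\Ucal_0$ has degree $e$, so it equals $\Ad u$ with $\omega(u)\neq0$. It commutes with $\tilde K$, so each $\tilde k(u)$ is a scalar multiple of $u$. Applying $\omega$, we see that the scalar is $1$, and $u\in\B(I_0)$. Thus $\theta_g^2$ and $\theta_{g^2}$ define equivalent representations of $\B$. By \eqref{eq:spin}, the numbers $h(g^2)$ and $4h(g)$ are congruent modulo $\Z$. Both lie in $[0,1)$, so they are equal.

For (iii), suppose that $h(g)=0$. A ground state $\sigma$ is then M\"obius invariant, so $\langle\sigma,\pi^g_I(\cdot)\sigma\rangle=\omega$ on $\B(I)$ for every $I$. By (i), we get $\omega(b_-b_+)=\chi(g)\,\omega(b_-b_+)$. Given $\chi\in\hat K$, Lemma \ref{lem:coboundary} provides a unitary $b_+\in\D(I_+)$ of charge $\chi$. As $\Omega$ is cyclic for $\D(I_-)$, there is $b_-\in\D(I_-)$ with $\omega(b_-b_+)\neq0$. Replacing $b_-$ by its component of charge $\bar\chi$ does not change this number. Hence $\chi(g)=1$ for all $\chi$, and $g=e$.
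\end{proof}

\begin{theorem}\label{thm:Lie}
The automorphism group of a completely rational conformal net is a compact Lie group.
\end{theorem}
\begin{proof}
Let $g$ belong to a subgroup of $G$ contained in $\Ocal$, and let $K\subset\Ocal$ be the closed subgroup generated by $g$. By Theorem \ref{thm:quadratic}, we have $4^nh(g)=h(g^{2^n})<1/4$ for all $n$. Therefore $h(g)=0$ and $g=e$. So $\Ocal$ contains no nontrivial subgroup. By the Peter-Weyl theorem, $G$ has a finite-dimensional unitary representation with kernel in $\Ocal$. This representation is faithful, and $G$ is a Lie group.
\end{proof}

\section{Noether currents}

We now differentiate the family of sectors from Theorem \ref{thm:quadratic}. In the first two subsections, $\B$ is any strongly additive conformal net with vacuum Hilbert space $H$, and rationality plays no role.

\subsection{Invertible sectors of small weight}

\begin{proposition}\label{prop:estimate}
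For every interval $I$, there is a constant $C$ with the following property. Let $\pi$ be an invertible representation of $\B$ of weight $0<h\leq1$, and let $\sigma$ be a ground state. Then there is a partial isometry $w:H\to H_\pi$ with $wb=\pi_I(b)w$ for all $b\in\B(I)$, and
\[
\|\sigma-w\Omega\|\leq C\sqrt h,\qquad\qquad\|\Omega-w^*w\Omega\|\leq C\sqrt h.
\]
\end{proposition}
\begin{proof}
Fix intervals $I_1,I_2\subset I'$ with disjoint closures. All implied constants depend only on these two intervals.

We first approximate $\sigma$ by a vector localized in $I_i$, for $i=1,2$. Write $U_\pi(\Lambda_{I_i}(s))=e^{isD_i}$. The generator $D_i$ is a fixed linear combination of $L_0$ and $L_{\pm1}$, so
\[
\langle\sigma,D_i\sigma\rangle=O(h),\qquad\qquad\|D_i\sigma\|^2=O(h).
\]
Let $\sigma_i=1_{[-1,1]}(D_i)\sigma$. Then $1-\|\sigma_i\|^2=\|\sigma-\sigma_i\|^2\leq\|D_i\sigma\|^2=O(h)$. Since $e^s1_{[-1,1]}(s)\leq1+s+s^2$ for all real $s$, we also have $\|e^{D_i/2}\sigma_i\|^2\leq1+O(h)$. By Lemma \ref{lem:modular}, there is a bounded operator $x_i:H\to H_\pi$ intertwining $\B(I_i')$ such that $x_i\Omega$ is within $h$ of $\sigma_i$ in the graph norm of $e^{D_i/2}$.

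Let $x_i=w_ia_i$ be the polar decomposition. Then $w_i$ intertwines $\B(I_i')$, and $a_i\in\B(I_i)$. As $\pi$ is invertible, $(x_ix_i^*)^{1/2}=\pi_{I_i}(c_i)$ for a positive $c_i\in\B(I_i)$. We have $\|a_i\Omega\|=\|x_i\Omega\|$ and, by Lemma \ref{lem:modular}, $\|c_i\Omega\|=\|e^{D_i/2}x_i\Omega\|$. Therefore
\begin{equation}\label{eq:norms}
\|\sigma-x_i\Omega\|^2=O(h),\qquad\|a_i\Omega\|^2=1+O(h),\qquad\|c_i\Omega\|^2\leq1+O(h).
\end{equation}
In particular, expanding $\|x_1\Omega-x_2\Omega\|^2=O(h)$ gives $\Re\langle x_1\Omega,x_2\Omega\rangle=1+O(h)$.

Next we compare the positive parts. We can write $x_i=\pi_{I_i}(c_i^{1/2})\,w_i\,a_i^{1/2}$. The operators $\pi_{I_1}(c_1^{1/2})$ and $\pi_{I_2}(c_2^{1/2})$ commute, $w_1$ intertwines $\B(I_2)$, and $w_2$ intertwines $\B(I_1)$. Hence
\[
\langle x_1\Omega,x_2\Omega\rangle=\big\langle w_1c_2^{1/2}a_1^{1/2}\Omega,\ w_2c_1^{1/2}a_2^{1/2}\Omega\big\rangle,
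\]
and by locality $2|\langle x_1\Omega,x_2\Omega\rangle|\leq\omega(a_1c_2)+\omega(a_2c_1)$. Together with \eqref{eq:norms}, this yields
\[
\|a_1\Omega-c_2\Omega\|^2+\|a_2\Omega-c_1\Omega\|^2\leq4+O(h)-4|\langle x_1\Omega,x_2\Omega\rangle|=O(h).
\]

Finally, we use that $a_1$ and $c_2$ are localized in separated intervals. Let $X=a_1\Omega-\omega(a_1)\Omega$ and $Y=c_2\Omega-\omega(c_2)\Omega$. With $r<1$ as in Lemma \ref{lem:cluster},
\[
(1-r)\big(\|X\|^2+\|Y\|^2\big)\leq\|X-Y\|^2\leq\|a_1\Omega-c_2\Omega\|^2=O(h).
\]
So $\omega(a_1)^2=\|a_1\Omega\|^2-\|X\|^2=1+O(h)$. Since $\omega(a_1)\geq0$, we conclude that $\|a_1\Omega-\Omega\|^2=O(h)$. The partial isometry $w=w_1$ now has the required properties, because
\[
\sigma-w\Omega=(\sigma-x_1\Omega)+w(a_1\Omega-\Omega),\qquad(1-w^*w)\Omega=(1-w^*w)(\Omega-a_1\Omega).\qedhere
\]
\end{proof}

\subsection{The derivative at the vacuum}

\begin{proposition}\label{prop:derivative}
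Let $t_n>0$ tend to zero. Let $\pi^n$ be invertible representations of $\B$ with weights $0<h_n=O(t_n^2)$ and ground states $\sigma_n$, and write $\omega_{n,I}(b)=\langle\sigma_n,\pi^n_I(b)\sigma_n\rangle$. After passing to a subsequence, there is $j\in V_1^\R$ such that
\[
\lim_{n\to\infty}\frac{\omega_{n,I}(b)-\omega(b)}{t_n}=C_j^{f}(b)
\]
for every interval $I$, every $b\in\B(I)$, and every real smooth $f$ with $f'=1$ on $I$.
\end{proposition}
\begin{proof}
\emph{Step 1: the limit exists.} Fix $I$, let $w_n$ be given by Proposition \ref{prop:estimate}, and write $\sigma_n=w_n\Omega+\eta_n$. Then $\|\eta_n\|=O(t_n)$. The projection $p_n=1-w_n^*w_n$ commutes with $\B(I)$, and $\|p_n\Omega\|=O(t_n)$. For self-adjoint $b\in\B(I)$, we obtain
\begin{align*}
\omega_{n,I}(b)-\omega(b)&=2\Re\langle w_n^*\eta_n,b\Omega\rangle+\langle\eta_n,\pi^n_I(b)\eta_n\rangle-\langle p_n\Omega,bp_n\Omega\rangle\\
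&=2\Re\langle w_n^*\eta_n,b\Omega\rangle+O(t_n^2)\|b\|.
\end{align*}
The vectors $y_n=t_n^{-1}L_{-1}\sigma_n$ are bounded, since $\|L_{-1}\sigma_n\|^2=2h_n$. For all $b\in\B(I)$, they satisfy
\[
\langle y_n,\pi^n_I(b)\sigma_n\rangle=\langle w_n^*y_n,b\Omega\rangle+O(t_n)\|b\|.
\]
We pass to a subsequence along which $t_n^{-1}w_n^*\eta_n$ and $w_n^*y_n$ converge weakly in $H$, for each of the countably many intervals whose endpoints are roots of unity. Every interval lies in one of these. Hence, for every $I$, there are a continuous real linear functional $\varphi_I$ on $\Scal(I)$ and a vector $y_I\in H$ such that
\[
\frac{\omega_{n,I}(b)-\omega(b)}{t_n}\to\varphi_I(b\Omega)\quad(b=b^*),\qquad\qquad\langle y_n,\pi_I^n(b)\sigma_n\rangle\to\langle y_I,b\Omega\rangle.
\]
The functionals $\varphi_I$ are compatible with inclusions, and $\varphi_I(\Omega)=0$. As $\sigma_n$ is an eigenvector of $L_0$, they also satisfy $\varphi_{r_sI}\circ U(r_s)=\varphi_I$.

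\emph{Step 2: only weight one contributes.} If $I\subset J$, then $y_I=y_J$ by cyclicity of $\Omega$. So $y=y_I$ does not depend on $I$. The vectors $\sigma_n$ and $y_n$ have $L_0$-eigenvalues $h_n$ and $h_n+1$. Rotating $b$ therefore gives $\langle y,e^{isL_0}b\Omega\rangle=e^{is}\langle y,b\Omega\rangle$, which means that $y\in V_1$.

Write $U_{\pi^n}(\Lambda_I(s))=e^{isD}$, where $D=\lambda L_0+\bar cL_1+cL_{-1}$ with $\lambda\in\R$ and $c\in\CC$ depending only on $I$. Then $D\sigma_n=\lambda h_n\sigma_n+ct_ny_n$. Let $b\in\B(I)$ be self-adjoint and $b_s=\Ad U(\Lambda_I(s))(b)$. By covariance,
\[
\frac{d}{ds}\,\omega_{n,I}(b_s)=2\Re\langle-iD\sigma_n,\pi^n_I(b_s)\sigma_n\rangle=2t_n\Re\langle-ic\,y_n,\pi_I^n(b_s)\sigma_n\rangle.
\]
We integrate, divide by $t_n$ and use dominated convergence. This gives
\[
\varphi_I\big(U(\Lambda_I(s))\zeta\big)-\varphi_I(\zeta)=2\int_0^s\Re\big\langle-ic\,y,\,U(\Lambda_I(s'))\zeta\big\rangle\,ds'
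\]
for $\zeta=b\Omega$, and by continuity for all $\zeta\in\Scal(I)$. If $\zeta$ is orthogonal to $\CC\Omega\oplus H_1$, then the right-hand side vanishes, and $U(\Lambda_I(s))\zeta\to0$ weakly as $s\to\infty$. Hence $\varphi_I(\zeta)=0$ for such $\zeta$.

\emph{Step 3: identification of the limit.} Let $v\in V_1^\R$. The maps $f_0\mapsto\varphi_I(\xi_v(f_0))$, defined for $\operatorname{supp}f_0\subset I$, glue to a rotation invariant distribution on $S^1$. It is therefore of the form $\ell(v)\frac1{2\pi}\int f_0\,d\vartheta$. Evaluating at one fixed $f_0$ shows that $\ell$ is a bounded real linear functional on $V_1^\R$. So $\ell(v)=\langle j,v\rangle$ for some $j\in V_1^\R$.

Let $f'=1$ on $I$. By Proposition \ref{prop:oneparticle}(ii) and (iii), the functionals $\varphi_I$ and $-2\Im\langle\xi_j(f),\cdot\,\rangle$ agree on $\Scal(I)\cap H_1$. Both vanish on the other two summands of $\Scal(I)$. This proves the claim for self-adjoint $b$, and hence for all $b$.
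\end{proof}

\subsection{Construction of the current}
By Theorem \ref{thm:quadratic}(i), the action of a symmetry on charged operators is the discrepancy between two ways of representing a neutral product. Differentiating this discrepancy proves our main result.

\begin{theorem}\label{thm:Noether}
Let $\A$ be a completely rational conformal net. Every continuous one-parameter subgroup $g_t$ of $\Aut(\A)$ has a Noether current.
\end{theorem}
\begin{proof}
For the trivial subgroup we take $v=0$. Otherwise, let $K$ be the closure of $\{g_t\mid t\in\R\}$, and let $\Ocal$, $\B=\D^{\tilde K}$ and $\pi^g$ be as in Theorem \ref{thm:quadratic}. Choose $t_0>0$ such that $g_{t_0}\neq e$ and $g_t\in\Ocal$ for $|t|\leq t_0$. Put $t_n=2^{-n}t_0$. The representations $\pi^n=\pi^{g_{t_n}}$ have weights
\[
h_n=4^{-n}h(g_{t_0})=\kappa t_n^2,\qquad\kappa>0.
\]
Proposition \ref{prop:derivative} gives a subsequence and a Hermitian weight one vector $j$ of $\B$. The modular conjugation of $\B$ is the restriction of that of $\D$, which is $\Theta\otimes\Theta$. Hence
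\[
2\pi j=v'\otimes\Omega+\Omega\otimes v,
\]
where $v',v$ are $K$-invariant Hermitian weight one vectors of $\A$. We show that $J_v$ is a Noether current.

Equation \eqref{eq:Ward} is M\"obius covariant, by Proposition \ref{prop:oneparticle}(i). We may thus assume that $I_1<I_0<I_2$ are bounded intervals with pairwise disjoint closures, all contained in a bounded interval $J$. Choose real smooth functions $f_1,f_2$ on $S^1$ such that
\[
f_1=\vartheta\ \text{ on }J,\qquad f_2=\vartheta\ \text{ to the left of }I_0,\qquad f_2=\vartheta-2\pi\ \text{ to the right of }I_0.
\]
Then $f_1'=1$ on $J$ and $f_2'=1$ on $I_0'$. The function $f=(f_1-f_2)/2\pi$ equals $0$ near $\bar I_1$ and $1$ near $\bar I_2$, and it suffices to prove \eqref{eq:Ward} for this $f$.

Let $a\in\A(I_1)$ and $b\in\A(I_2)$ have charges $\chi',\chi\in\hat K$, and write $\chi(g_t)=e^{iqt}$. We claim that
\begin{equation}\label{eq:charged}
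iq\,\omega(ab)=C_v^f(ab).
\end{equation}
If $\chi'\neq\bar\chi$, both sides vanish, because $\Omega$ and $\xi_v(f)$ are $K$-invariant. If $\chi'=\bar\chi$, let $x=1\otimes ab$. Theorem \ref{thm:quadratic}(i) gives $\omega_{n,J}(x)=e^{iqt_n}\omega_{n,I_0'}(x)$, that is,
\[
\frac{\omega_{n,J}(x)-\omega(x)}{t_n}-\frac{\omega_{n,I_0'}(x)-\omega(x)}{t_n}=\frac{e^{iqt_n}-1}{t_n}\,\omega_{n,I_0'}(x).
\]
By Proposition \ref{prop:derivative}, the right-hand side tends to $iq\,\omega(ab)$, and the left-hand side tends to
\[
C_j^{f_1}(x)-C_j^{f_2}(x)=C_{2\pi j}^f(1\otimes ab)=C_v^f(ab).
\]
This proves \eqref{eq:charged}. Multiplying by $e^{iqs}$ and integrating, we obtain
\[
\omega\big(a\,g_t(b)\big)-\omega(ab)=\int_0^tC_v^f\big(a\,g_s(b)\big)\,ds .
\]
Both sides are normal in $a$ and in $b$ separately. The operators with a definite charge span $\sigma$-weakly dense subspaces of $\A(I_1)$ and $\A(I_2)$, so the identity holds for all $a$ and $b$. The integrand is continuous in $s$, and \eqref{eq:Ward} follows.
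\end{proof}

\begin{corollary}\label{cor:dim}
Let $\A$ be a completely rational conformal net. Two one-parameter subgroups of $\Aut(\A)$ with a common Noether current are equal, and $\dim\Aut(\A)\leq\dim V_1$. If $V_1=0$, then $\Aut(\A)$ is finite.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:Lie}, $G=\Aut(\A)$ is a compact Lie group. Fix $I_1,I_2$ and $f$ as in Definition \ref{def:Noether}. Let $E\subset\A(I_2)$ consist of the elements whose $G$-orbit spans a finite-dimensional space. It is $\sigma$-weakly dense, and the Lie algebra $\mathfrak g$ of $G$ acts on it.

To $X\in\mathfrak g$ we assign the bilinear form $(a,b)\mapsto\omega(aX(b))$ on $\A(I_1)\times E$. If this form vanishes, then $X(b)\Omega=0$ for all $b\in E$, so $X=0$. The assignment is thus linear and injective, which gives the first claim. By Theorem \ref{thm:Noether}, its image is contained in the image of the real linear map on $V_1^\R$ sending $v$ to $(a,b)\mapsto C_v^f(ab)$. This bounds the dimension. A compact Lie group of dimension zero is finite.
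\end{proof}

We finish with vertex operator algebras, for which we follow the terminology of \cite{CKLW18}. A \emph{derivation} of $V$ is a linear map $d$ which annihilates the conformal vector and satisfies $[d,Y(a,z)]=Y(da,z)$. For $v\in V_1$, we write $Y(v,z)=\sum_nv_nz^{-n-1}$.

\begin{corollary}\label{cor:VOA}
Let $V$ be a simple unitary strongly local vertex operator algebra whose conformal net $\A_V$ is completely rational. Every derivation of $V$ equals $v_0$ for some $v\in V_1$.
\end{corollary}
\begin{proof}
The PCT operator is an antilinear automorphism of $V$ of order two. So every derivation is a complex linear combination of two derivations commuting with it. Let $d$ be one of the latter. It preserves the finite-dimensional weight spaces, so it exponentiates to automorphisms $e^{td}$. These commute with the PCT operator and preserve the normalized invariant bilinear form, hence they are unitary. By \cite[Ch.~6]{CKLW18}, they extend to a continuous one-parameter subgroup of $\Aut(\A_V)$. Let $J_v$ be a Noether current for it.

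For a weight one vector whose vertex operator is Hermitian, the smeared vertex operators are affiliated with $\A_V$ and send $\Omega$ to $\xi_v(f)$. These vectors therefore make up the real form $V_1^\R$. In particular, $Y(v,z)$ is a Hermitian field with $[v_m,v_n]=m\|v\|^2\delta_{m+n,0}$. Its exponentials $W(f)=e^{iY(v,f)}$ satisfy the Weyl relations, and $W(f)\in\A_V(I)$ if $\operatorname{supp}f\subset I$.

Let $a,b,f$ be as in Definition \ref{def:Noether}. We have $e^{itv_0}=W(tf)W(t(1-f))$. The first factor commutes with $a$ and the second with $b$, so
\[
\omega\big(a\,e^{itv_0}be^{-itv_0}\big)=\big\langle W(-tf)\Omega,\ ab\,W(-tf)\Omega\big\rangle .
\]
The derivative at $t=0$ is $C_v^f(ab)$. Thus $J_v$ is also a Noether current for the group of unitary automorphisms $e^{itv_0}$. By Corollary \ref{cor:dim}, $d=iv_0$.
\end{proof}

\appendix
\section{Technical proofs}\label{app:technical}

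The first lemma is the form of automatic continuity used in Propositions \ref{prop:inner} and \ref{prop:existence}. It is well known.

\begin{lemma}\label{lem:open}
A continuous homomorphism $p:\Gamma\to\Gamma'$ of Polish groups whose image has finite index is open.
\end{lemma}
\begin{proof}
Let $W$ be a neighbourhood of the identity in $\Gamma$, and choose an open neighbourhood $W_1$ with $W_1^{-1}W_1\subset W$. Countably many translates of $p(W_1)$ cover $\Gamma'$, so $p(W_1)$ is not meagre. It is analytic, and hence has the Baire property. By Pettis' theorem \cite[Thm.~9.9]{Kec95}, the set $p(W_1)^{-1}p(W_1)\subset p(W)$ is a neighbourhood of the identity.
\end{proof}

The next lemma enters Proposition \ref{prop:equivariant} and Theorem \ref{thm:quadratic}. It is the usual vanishing of cocycles for such actions, with control of the coboundary.

\begin{lemma}\label{lem:coboundary}
Let $\D$ be a conformal net on $H$, let $K\subset\Aut(\D)$ be a compact abelian subgroup, and let $I$ be an interval.
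\begin{enumerate}
\item Every $\chi\in\hat K$ is the charge of a unitary in $\D(I)$.
\item Let $z_k\in\D(I)$ be unitaries such that $Z_k=z_kk$ is a strongly continuous representation of $K$, and let $P$ be the projection onto its invariant vectors. For every $\delta>0$, there is a unitary $v\in\D(I)$ with $z_k=v\,k(v)^*$ for all $k$, and $\Re\omega(v)>\|P\Omega\|^2-\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\B=\D^K$, and let $\mathbb E$ denote averaging over $K$.

(i) The polar part of a nonzero element of charge $\chi$ is a partial isometry of charge $\chi$. Its initial and final projections lie in the type III factor $\B(I)$, so they are equivalent to $1$ there. Multiplying by partial isometries of $\B(I)$ gives a unitary of charge $\chi$. The charges which occur therefore form a subgroup of $\hat K$. It separates the points of $K$, because $\Omega$ is cyclic for $\D(I)$. Hence it is all of $\hat K$.

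(ii) Both $Z_k$ and $k$ implement the automorphism $k$ on $\D(I')$. By (i), applied to $I'$, the subspaces $PH$ and $H^K$ are cyclic for $\D(I')$. They are nonzero separable normal modules over the type III factor $\B(I')$, so there is a $\B(I')$-linear unitary $u_0:H^K\to PH$. For $a,a'\in\D(I')$ and $\zeta,\zeta'\in H^K$,
\[
\langle au_0\zeta,a'u_0\zeta'\rangle=\langle u_0\zeta,\mathbb E(a^*a')u_0\zeta'\rangle=\langle\zeta,\mathbb E(a^*a')\zeta'\rangle=\langle a\zeta,a'\zeta'\rangle .
\]
So $a\zeta\mapsto au_0\zeta$ extends to a unitary $u\in\D(I')'=\D(I)$. It satisfies $Z_ku=uk$, that is, $z_k=u\,k(u)^*$. Consequently,
\[
\omega\big(u\,\mathbb E(u^*)\big)=\int_K\langle\Omega,Z_k\Omega\rangle\,dk=\|P\Omega\|^2 .
\]
The unitaries of a von Neumann algebra without minimal projections are weakly dense in its unit ball \cite{Dye53}. We can thus choose a unitary $s\in\B(I)$ with $|\omega(us)-\omega(u\,\mathbb E(u^*))|<\delta$, and take $v=us$.
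\end{proof}

The last two lemmas are used in Proposition \ref{prop:estimate}. The first is the index one case of the main formula of \cite{Lon97}, and the second is a variant of the cluster theorem of \cite{FJ96}. We include proofs in the forms we need.

\begin{lemma}\label{lem:modular}
Let $\pi$ be an invertible representation of $\B$, and write $U_\pi(\Lambda_I(s))=e^{isD}$. The vectors $x\Omega$, where $x:H\to H_\pi$ is bounded and intertwines $\B(I')$, form a core for $e^{D/2}$, and
\[
\|e^{D/2}x\Omega\|^2=\omega\big(\pi_I^{-1}(xx^*)\big).
\]
\end{lemma}
\begin{proof}
Let $N=\pi_I(\B(I))$, so that $N'=\pi_{I'}(\B(I'))$. Let $\Delta_I$ be Connes' spatial derivative of the state $\omega\circ\pi_I^{-1}$ on $N$ with respect to the state $\omega\circ\pi_{I'}^{-1}$ on $N'$ \cite{Con80}. By definition, it is the positive operator associated with the closure of the quadratic form $x\Omega\mapsto\omega(\pi_I^{-1}(xx^*))$. So we have to show that $\Delta_I=e^D$.

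By \cite{Con80}, we have $\Delta_{I'}=\Delta_I^{-1}$, and $\Delta_I^{is}$ implements the modular automorphism at time $s$ on $N$ and at time $-s$ on $N'$. By the Bisognano-Wichmann theorem, $U_\pi(\Lambda_I(s))$ implements the same automorphisms. As $N$ is a factor, $\Delta_I^{is}=c_I^{is}\,U_\pi(\Lambda_I(s))$ for some $c_I>0$. M\"obius covariance shows that $c_I$ does not depend on $I$. On the other hand, $c_{I'}=c_I^{-1}$. Hence $c_I=1$.
\end{proof}

\begin{lemma}\label{lem:cluster}
Let $I_1,I_2$ be intervals with disjoint closures. There is $r<1$, depending only on the intervals, such that
\[
|\omega(a_1a_2)|\leq r\,\|a_1\Omega\|\,\|a_2\Omega\|
\]
for all self-adjoint $a_i\in\B(I_i)$ with $\omega(a_i)=0$.
\end{lemma}
\begin{proof}
Choose $0<\varepsilon<\pi$ such that $I_1$ is disjoint from the rotations of $I_2$ by all angles $|s|<\varepsilon$. The function $\Phi(z)=\langle a_1\Omega,z^{L_0}a_2\Omega\rangle$ is continuous on the closed unit disc and holomorphic inside. It is bounded by $\|a_1\Omega\|\|a_2\Omega\|$, and $\Phi(0)=0$. By locality, $\Phi(e^{is})$ is real for $|s|<\varepsilon$.

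By Schwarz reflection, $\Phi$ extends with the same bound to the complement in the Riemann sphere of the arc $\{e^{is}\mid\varepsilon\leq|s|\leq\pi\}$. Let $\psi$ map this domain conformally onto the open unit disc, with $\psi(0)=0$. The Schwarz lemma gives the claim with $r=|\psi(1)|$.
\end{proof}

\section{Example. Nets generated by $U(1)$-currents}\label{app:example}

We illustrate the argument on free currents, and show that complete rationality cannot be omitted from Theorem \ref{thm:Noether}.

Let $\B$ be the net generated by one current $J=J_j$, with $\|j\|=1$ and Weyl operators $W(f)=e^{iJ(f)}$. It has invertible representations $\pi^t$, for $t\in\R$, in which the zero mode of $J$ acts by $t$ \cite{BMT88}. Their weights are $h(t)=t^2/2$. The quadratic form $e^{2\pi ih(t)}$ has the bicharacter $e^{2\pi ist}$, which is of the kind that classifies the Tambara-Yamagami categories for $\R$ in \cite{MS25}. If $f'=1$ on $I$, then the ground state $\sigma_t$ satisfies
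\[
\langle\sigma_t,\pi^t_I(b)\sigma_t\rangle=\omega\big(W(tf)\,b\,W(tf)^*\big),\qquad b\in\B(I).
\]
The derivative at $t=0$ is $C_j^f(b)$, as in Proposition \ref{prop:derivative}. This functional is nonzero on $\B(I)$, so the order $\sqrt h$ in Proposition \ref{prop:estimate} is optimal.

Now let $\A=\B\otimes\B$. This net is split and strongly additive, but its $\mu$-index is infinite. The group $SO(2)$ acts faithfully on $\A$ by rotating the two currents, and $V_1^\R=\R^2$. Let $I_1,I_2$ and $f$ be as in Definition \ref{def:Noether}. Since $f'$ vanishes on $I_1\cup I_2$, the Weyl operators $W_v(tf)$ commute with $\A(I_1)$ and $\A(I_2)$ for every $v\in V_1^\R$. So the right-hand side of \eqref{eq:Ward} is always zero. The left-hand side is nonzero when $b$ has nonzero charge and $\omega(ab)\neq0$. Hence this symmetry has no Noether current.

\begin{thebibliography}{CKLW18}

\bibitem[BCM22]{BCM22} V.~Benedetti, H.~Casini, J.~M.~Mag\'an. Generalized symmetries and Noether's theorem in QFT. \emph{J. High Energy Phys.} 08 (2022), 304.

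\bibitem[BDL86]{BDL86} D.~Buchholz, S.~Doplicher, R.~Longo. On Noether's theorem in quantum field theory. \emph{Ann. Physics} 170 (1986), 1--17.

\bibitem[BK26]{BK26} M.~Bischoff, P.~Karmakar. Anomalies for compact simple Lie groups via $G$-kernels for loop group nets. arXiv:2610.23321.

\bibitem[BMT88]{BMT88} D.~Buchholz, G.~Mack, I.~Todorov. The current algebra on the circle as a germ of local field theories. \emph{Nuclear Phys. B Proc. Suppl.} 5B (1988), 20--56.

\bibitem[Car99]{Car99} S.~Carpi. Quantum Noether's theorem and conformal field theory: a study of some models. \emph{Rev. Math. Phys.} 11 (1999), 519--532.

\bibitem[CKLW18]{CKLW18} S.~Carpi, Y.~Kawahigashi, R.~Longo, M.~Weiner. From vertex operator algebras to conformal nets and back. \emph{Mem. Amer. Math. Soc.} 254 (2018), no.~1213.

\bibitem[Con80]{Con80} A.~Connes. On the spatial theory of von Neumann algebras. \emph{J. Funct. Anal.} 35 (1980), 153--164.

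\bibitem[CW05]{CW05} S.~Carpi, M.~Weiner. On the uniqueness of diffeomorphism symmetry in conformal field theory. \emph{Comm. Math. Phys.} 258 (2005), 203--221.

\bibitem[DFK04]{DFK04} C.~D'Antoni, K.~Fredenhagen, S.~K\"oster. Implementation of conformal covariance by diffeomorphism symmetry. \emph{Lett. Math. Phys.} 67 (2004), 239--247.

\bibitem[DG02]{DG02} C.~Dong, R.~L.~Griess. Automorphism groups and derivation algebras of finitely generated vertex operator algebras. \emph{Michigan Math. J.} 50 (2002), 227--239.

\bibitem[DL83]{DL83} S.~Doplicher, R.~Longo. Local aspects of superselection rules II. \emph{Comm. Math. Phys.} 88 (1983), 399--409.

\bibitem[DL84]{DL84} S.~Doplicher, R.~Longo. Standard and split inclusions of von Neumann algebras. \emph{Invent. Math.} 75 (1984), 493--536.

\bibitem[Dop82]{Dop82} S.~Doplicher. Local aspects of superselection rules. \emph{Comm. Math. Phys.} 85 (1982), 73--86.

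\bibitem[Dye53]{Dye53} H.~A.~Dye. The unitary structure in finite rings of operators. \emph{Duke Math. J.} 20 (1953), 55--69.

\bibitem[FJ96]{FJ96} K.~Fredenhagen, M.~J\"or\ss. Conformal Haag-Kastler nets, pointlike localized fields and the existence of operator product expansions. \emph{Comm. Math. Phys.} 176 (1996), 541--554.

\bibitem[GL96]{GL96} D.~Guido, R.~Longo. The conformal spin and statistics theorem. \emph{Comm. Math. Phys.} 181 (1996), 11--35.

\bibitem[GLW98]{GLW98} D.~Guido, R.~Longo, H.-W.~Wiesbrock. Extensions of conformal nets and superselection structures. \emph{Comm. Math. Phys.} 192 (1998), 217--244.

\bibitem[Hen19]{Hen19} A.~Henriques. Loop groups and diffeomorphism groups of the circle as colimits. \emph{Comm. Math. Phys.} 366 (2019), 537--565.

\bibitem[HO21]{HO21} D.~Harlow, H.~Ooguri. Symmetries in quantum field theory and quantum gravity. \emph{Comm. Math. Phys.} 383 (2021), 1669--1804.

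\bibitem[IK02]{IK02} M.~Izumi, H.~Kosaki. On a subfactor analogue of the second cohomology. \emph{Rev. Math. Phys.} 14 (2002), 733--757.

\bibitem[Kat52]{Kat52} T.~Kato. Notes on some inequalities for linear operators. \emph{Math. Ann.} 125 (1952), 208--212.

\bibitem[Kec95]{Kec95} A.~S.~Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem[KLM01]{KLM01} Y.~Kawahigashi, R.~Longo, M.~M\"uger. Multi-interval subfactors and modularity of representations in conformal field theory. \emph{Comm. Math. Phys.} 219 (2001), 631--669.

\bibitem[KS01]{KS01} M.~Kontsevich, Y.~Soibelman. Homological mirror symmetry and torus fibrations. In \emph{Symplectic Geometry and Mirror Symmetry}, World Scientific, 2001, 203--263.

\bibitem[Lon97]{Lon97} R.~Longo. An analogue of the Kac-Wakimoto formula and black hole conditional entropy. \emph{Comm. Math. Phys.} 186 (1997), 451--479.

\bibitem[LX04]{LX04} R.~Longo, F.~Xu. Topological sectors and a dichotomy in conformal field theory. \emph{Comm. Math. Phys.} 251 (2004), 321--364.

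\bibitem[MS25]{MS25} A.~Mar\'in-Salvador. Continuous Tambara-Yamagami tensor categories. arXiv preprint, March 2025.

\bibitem[MS26a]{MS26a} A.~Mar\'in-Salvador. Twisted representations of conformal nets and crossed balanced tensor categories. arXiv:2606.03623.

\bibitem[MS26b]{MS26c} A.~Mar\'in-Salvador. The crossed braided tensor category of twisted and untwisted representations of the Heisenberg conformal net. arXiv:2608.02574.

\bibitem[MT10]{MT10} G.~Morsella, L.~Tomassini. From global symmetries to local currents: the free (scalar) case in four dimensions. \emph{Rev. Math. Phys.} 22 (2010), 91--115.

\bibitem[M\"ug05]{Mug05} M.~M\"uger. Conformal orbifold theories and braided crossed $G$-categories. \emph{Comm. Math. Phys.} 260 (2005), 727--762.

\bibitem[OAI26]{OAI26} OpenAI. Strongly rational unitary vertex operator algebras and conformal nets. Preprint, September 2026, \url{github.com/openai/math}.

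\bibitem[OW24]{OW24} H.~Ooguri, Y.~Wang. Universal bounds on CFT distance conjecture. arXiv:2405.00674.

\bibitem[Wei06]{Wei06} M.~Weiner. Conformal covariance and positivity of energy in charged sectors. \emph{Comm. Math. Phys.} 265 (2006), 493--506.

\bibitem[Xu05]{Xu05} F.~Xu. Strong additivity and conformal nets. \emph{Pacific J. Math.} 221 (2005), 167--199. Numbering as in arXiv:math/0303266.

\end{thebibliography}
\end{document}
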